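\documentclass[11pt]{amsart}

\usepackage{amsthm, amssymb, amsmath}
\usepackage[all]{xy}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}

\def\Ql{\overline{\mathbb{Q}}_\ell}
\def\Gm{\mathbb{G}_m}
\def\Aone{\mathbb{A}^1}
\def\xcoch{\mathbb{X}_*}
\def\cent{\Ql[\xcoch(T)]^{W}}
\def\tilW{\widetilde{W}}
\def\upH{\textup{H}}
\def\Spr{\textup{Spr}}
\def\Fl{\textup{Fl}}
\def\Gr{\textup{Gr}}
\def\rs{\textup{rs}}
\def\bI{\mathbf{I}}
\def\bP{\mathbf{P}}
\def\frg{\mathfrak{g}}
\def\frt{\mathfrak{t}}
\def\frb{\mathfrak{b}}
\def\frl{\mathfrak{l}}
\def\fri{\mathfrak{i}}
\def\frI{\mathfrak{I}}
\def\calO{\mathcal{O}}
\def\calE{\mathcal{E}}
\def\calF{\mathcal{F}}
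\def\calI{\mathcal{I}}
\def\calL{\mathcal{L}}
\def\calP{\mathcal{P}}
\def\calQ{\mathcal{Q}}
\def\calT{\mathcal{T}}
\def\calY{\mathcal{Y}}
\def\calZ{\mathcal{Z}}
\def\Ah{\mathcal{A}^{\heartsuit}}
\def\Mpar{\mathcal{M}^{\textup{par}}}
\def\fpar{f^{\textup{par}}}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\numberwithin{equation}{section}
\title[The spherical part of the Springer action]{A local computation of the spherical part of the affine Springer action}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14M15, 20G25, 20F55, 14H60}

\begin{document}

\begin{abstract}
Yun proved, using the Hitchin fibration, that the center of the group algebra of the extended affine Weyl group acts on the compactly supported cohomology of an affine Springer fiber through the component group of the centralizer. We give a short proof which takes place on the formal disk. It works equally well for homology, where the statement was known up to a filtration, and so it establishes the whole conjecture of Goresky--Kottwitz--MacPherson and Bezrukavnikov--Varshavsky.

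The same computation gives Yun's theorem on parabolic Hitchin fibers, without any codimension hypothesis.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over an algebraically closed field $k$ of zero or large characteristic (see \S\ref{ss:G}), with Lie algebra $\frg$. Put $F=k((t))$ and $\calO=k[[t]]$. Let $\bI\subset G(F)$ be the standard Iwahori subgroup, $\fri$ its Lie algebra and $\Fl=G(F)/\bI$ the affine flag variety. To a regular semisimple element $\gamma\in\frg(F)$, Kazhdan and Lusztig \cite{KL88} attach the {\em affine Springer fiber}
\begin{equation*}
\Spr_\gamma=\{g\bI\in\Fl\mid \Ad(g^{-1})\gamma\in\fri\}.
\end{equation*}
With its reduced structure, it is a scheme locally of finite type over $k$.

The (co)homology of $\Spr_\gamma$ has two kinds of symmetry. The centralizer $G_\gamma(F)$ acts by left translation, and on (co)homology only its component group $\pi_0(G_\gamma(F))$ matters. The extended affine Weyl group $\tilW=\xcoch(T)\rtimes W$ acts by a construction of Lusztig \cite{Lu}. The center of $\Ql[\tilW]$ is its {\em spherical part} $\cent$, and there is a canonical homomorphism (see \S\ref{ss:sigma})
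\begin{equation*}
\sigma_\gamma:\cent\to\Ql[\pi_0(G_\gamma(F))].
\end{equation*}
The following statement was conjectured by Goresky, Kottwitz and MacPherson, and independently by Bezrukavnikov and Varshavsky; see the introduction of \cite{Y}.

\begin{theorem}[Local Main Theorem]\label{th:loc}
Let $\gamma\in\frg(F)$ be regular semisimple and let $z\in\cent$. For every $i$, the elements $z$ and $\sigma_\gamma(z)$ induce the same endomorphism of $\upH^i_c(\Spr_\gamma)$, and the same endomorphism of $\upH_i(\Spr_\gamma)$.
\end{theorem}

The assertion about $\upH^i_c$ is the main theorem of Yun \cite{Y}. For $\upH_i$, he proved the assertion on the graded pieces of a filtration. Our aim is to give a direct proof which treats both cases at once.

Yun derived his local theorem from a global one. Let $X$ be a connected smooth projective curve, and let $\fpar:\Mpar\to\Ah\times X$ be the parabolic Hitchin fibration over the generically regular semisimple part $\Ah$ of the Hitchin base. The sheaves $\mathbf{R}^i\fpar_!\Ql$ carry actions of $\tilW$ and of $\pi_0(\calP/\Ah)$, where $\calP$ is Ng\^o's Picard stack. Each $z\in\cent$ determines a section $\sigma(z)$ of $\Ql[\pi_0(\calP/\Ah)]$. We recall these definitions in \S\ref{ss:globaldef}.

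\begin{theorem}[Global Main Theorem]\label{th:glob}
For every $z\in\cent$ and every $i$, the endomorphisms of $\mathbf{R}^i\fpar_!\Ql$ induced by $z$ and by $\sigma(z)$ agree on $\Ah\times X$.
\end{theorem}

In \cite{Y} this is proved on an open subset where a certain codimension estimate holds; in characteristic zero that subset is everything. The parahoric variants of both theorems, including the one for the usual Hitchin fibration, follow by taking invariants under the Weyl group of the parahoric.

\subsection{Earlier work}
Yun's theorem is an input to \cite{BKV}, \cite{BV} and \cite{BoKV2}, and we know of no proof other than the original one. That proof first treats Hitchin fibers and then parabolic Hitchin fibers, using global Springer theory \cite{GS} and codimension estimates on the Hitchin base. It then approximates $\gamma$ by global data, and embeds $\upH^*_c(\Spr_\gamma)$ into the cohomology of a rigidified Hitchin fiber by means of Ng\^o's product formula. We need none of these steps, and we take only definitions from \cite{Y}.

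We do borrow two ideas. The first is to obtain central operators from Hecke modifications at a second point, which then collides with the marked point. This comes from Gaitsgory \cite{Ga}. It was applied to the present problem, together with a homotopy argument, by Yun in the proof of his global theorem.

The second is to realize a Weyl group action by top-dimensional cycles on a Steinberg variety, which can be recognized on the regular semisimple locus. See \cite{KL80} for the classical case and \cite{GS} for the global case. Affine convolution actions appear in \cite{Va}, \cite{HKW} and \cite{GKO}, and a sheaf-theoretic version appears in \cite{BoKV1}. Lemma \ref{l:weight} and Proposition \ref{p:springer} are elementary forms of this principle. What we add is Proposition \ref{p:key}.

\subsection{Idea of the proof}
A Hecke correspondence acts on cohomology once we choose a rule for integrating along its fibers. We call such a rule a {\em transfer}. A dimension count shows that the transfers defined for all elements of $\fri$ simultaneously form the algebra $\Ql[\tilW]$, and they act by Lusztig's operators.

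To get a central element, we modify at a point $t=x$ and let $x$ tend to $0$. For a given $\gamma$, take $x$ to be the generic point of the formal disk. There $\gamma$ is regular semisimple, so the modifications are translations by loops $\lambda(t-x)$ in the centralizer. Suppose that $G_\gamma$ splits over $k((u))$ with $u^m=t$, and write $x=y^m$. Up to a factor which can be deformed to $1$, the loop $\lambda(t-x)$ equals
\begin{equation*}
\Nm_{k((u))/F}\,\lambda(u-y).
\end{equation*}
This expression still makes sense at $y=0$, where it is the standard representative of the image of $\lambda$ in $\pi_0(G_\gamma(F))$.

\subsection{Convention}
Sheaves are \'etale $\Ql$-sheaves, with $\ell$ invertible in $k$, and functors are derived. For stacks we use \cite{LO}. We ignore Tate twists, and we do not distinguish a space from its reduction when taking cohomology. If $M$ is locally of finite type over $k$, then
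\begin{equation*}
\upH^i_c(M)=\varinjlim\upH^i_c(U),\qquad \upH_i(M)=\varinjlim\upH^i(U)^\vee,\qquad \upH^i(M)=\varprojlim\upH^i(U),
\end{equation*}
where $U$ runs over the open subsets of finite type. Thus $\upH^i(M)$ is the dual of $\upH_i(M)$. A linear map is determined by its transpose, so we shall work with $\upH^i$ in place of $\upH_i$. The symbol $\upH^i_{(c)}$ stands for either $\upH^i$ or $\upH^i_c$.

For a proper representable morphism $p:Z\to S$, a {\em transfer} is an element of
\begin{equation*}
\Tr(Z/S):=\Hom(p_*\Ql,\Ql).
\end{equation*}
For example, restriction to a section $s$ of $p$ is a transfer $[s]$. The general facts we need about transfers are proved in Appendix \ref{a:tr}.

\subsection{Notations for $G$}\label{ss:G}
Fix a maximal torus and a Borel subgroup $T\subset B\subset G$, with Lie algebras $\frt\subset\frb$ and Weyl group $W$. The group $\bI$ is the preimage of $B$ in $G(\calO)$. We identify $\tilW$ with $N_G(T)(F)/T(\calO)$, sending $\lambda\in\xcoch(T)$ to $t^\lambda=\lambda(t)$. We also regard $\tilW$ as a subset of $\Fl$. As $\Lambda$ runs over the $W$-orbits in $\xcoch(T)$, the sums $z_\Lambda=\sum_{\lambda\in\Lambda}t^\lambda$ form a basis of $\cent$. To measure poles, we fix a closed embedding $G\subset\textup{GL}_r$.

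As in \cite{Y}, the characteristic of $k$ is zero or greater than twice the Coxeter number. In particular every maximal torus of $G_F$ splits over a tame extension, and the adjoint action map
\begin{equation}\label{torsor}
G\times\frt^{\rs}\to\frg^{\rs}
\end{equation}
is an $N_G(T)$-torsor. Here the superscript $\rs$ denotes the regular semisimple locus.

\section{Local Springer action}\label{s:loc}

We recall the objects in Theorem \ref{th:loc} and then express the Springer action by transfers. Write $M=\Spr_\gamma$.

\subsection{The two actions}\label{ss:actions}
Let $\bP\supset\bI$ be a parahoric subgroup, with Levi quotient $L$ and Weyl group $W_\bP\subset\tilW$. Let $B_L\subset L$ be the image of $\bI$, and let $M_\bP\subset G(F)/\bP$ be defined like $M$, with $\Lie\bP$ in place of $\fri$. Reducing $\Ad(g^{-1})\gamma$ to the Levi quotient gives a Cartesian square
\begin{equation}\label{cart}
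\xymatrix{M\ar[r]\ar[d]_{\nu} & [\frb_L/B_L]\ar[d]^{\pi}\\ M_\bP\ar[r] & [\frl/L].}
\end{equation}
Classical Springer theory provides an action of $W_\bP$ on $\pi_*\Ql$. The stalk at a point of $\frt^{\rs}$ is the space of functions on $W_\bP$, and there the action is by right translation. By proper base change, $W_\bP$ acts on $\nu_*\Ql$ and hence on $\upH^i_{(c)}(M)$. An element $\omega$ of the subgroup $\Omega\subset\tilW$ normalizing $\bI$ acts by pullback along $g\bI\mapsto g\omega\bI$. The groups $W_\bP$ and $\Omega$ generate $\tilW$, and these operators define the Springer action (\cite{Lu}, \cite[\S2]{Y}).

An element $h\in G_\gamma(F)$ acts by the pullback $h^*$ along $g\bI\mapsto hg\bI$. On homology we use the transposes of all these operators. Other choices of left and right actions may replace $\lambda$ by $-\lambda$ in the definition of $\sigma_\gamma$; the correct sign is always dictated by the case $G=T$.

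\subsection{The map $\sigma_\gamma$}\label{ss:sigma}
Choose $m$ invertible in $k$ such that the torus $G_\gamma$ splits over $F'=k((u))$, where $u^m=t$. Choose $g_0\in G(F')$ conjugating $T$ to $G_\gamma$. Each $\lambda\in\xcoch(T)$ gives a cocharacter $\lambda_\gamma=g_0\lambda g_0^{-1}$ of $G_\gamma$ over $F'$. The map $\sigma_\gamma$ is induced by $\lambda\mapsto\lambda_\gamma$ and the Kottwitz isomorphism
\begin{equation*}
\pi_0(G_\gamma(F))\cong\xcoch(G_\gamma)_{\Gal(F'/F)}
\end{equation*}
(\cite[\S7]{Ko}, \cite[Theorem 5.1]{PR}). To make it explicit, put
\begin{equation*}
\rho_\lambda=\Nm_{F'/F}\circ\lambda_\gamma:\Res_{F'/F}\Gm\to G_\gamma,\qquad h_\lambda=\rho_\lambda(u)\in G_\gamma(F).
\end{equation*}
The Kottwitz isomorphism is functorial in the torus, and for $\Res_{F'/F}\Gm$ it is the valuation of $F'$. So it sends $h_\lambda$ to the class of $\lambda_\gamma$, and
\begin{equation}\label{sigma}
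\sigma_\gamma(z_\Lambda)=\sum_{\lambda\in\Lambda}[h_\lambda].
\end{equation}

\subsection{Universal transfers}\label{ss:univ}
Let $Y_d\subset\Fl$ consist of the $g\bI$ for which the matrices $t^dg$ and $t^dg^{-1}$ are integral. It is projective and $\bI$-stable. Let $\bI_n$ and $\fri_n$ be the images of $\bI$ and $\fri$ modulo $t^n$. If $n>2d$, then $\bI$ acts on $Y_d$ through $\bI_n$. Moreover, for $g\bI\in Y_d$, the class of $\Ad(g^{-1})\xi$ modulo $t^{n-2d}\frg(\calO)$ depends only on $\xi$ modulo $t^n\frg(\calO)$. We may therefore define stacks of finite type
\begin{equation*}
Q_n=[\fri_n/\bI_n],\qquad Z_{d,n}=\big[\{(\xi,g\bI)\in\fri_n\times Y_d\mid\Ad(g^{-1})\xi\in\fri\}/\bI_n\big].
\end{equation*}
There is a proper projection $p:Z_{d,n}\to Q_n$, and a morphism $q:Z_{d,n}\to Q_{n-2d}$ sending $(\xi,g\bI)$ to $\Ad(g^{-1})\xi$. A {\em universal transfer} is an element of
\begin{equation*}
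\calT=\varinjlim_{d,n}\Tr(Z_{d,n}/Q_n),
\end{equation*}
where we push forward to increase $d$ and pull back to increase $n$.

The {\em convolution} of $\tau\in\Tr(Z_{d,n}/Q_n)$ and $\tau'\in\Tr(Z_{e,n-2d}/Q_{n-2d})$, written $\tau*\tau'$, is the pushforward of the composite transfer $\tau\circ q^*\tau'$ along
\begin{equation*}
Z_{d,n}\times_{q,p}Z_{e,n-2d}\to Z_{d+e,n},\qquad(\xi,g,g')\mapsto(\xi,gg').
\end{equation*}

\begin{lemma}\label{l:weight}
The fiber of $p:Z_{d,n}\to Q_n$ over a constant element $\xi\in\frt^{\rs}(k)$ is the finite set $\tilW\cap Y_d$. Hence the stalk of $\tau\in\calT$ at $\xi$ is a linear combination $\wt(\tau)\in\Ql[\tilW]$ of points of this set. This {\em weight} does not depend on $\xi$, the map $\wt:\calT\to\Ql[\tilW]$ is bijective, and $\wt(\tau*\tau')=\wt(\tau)\wt(\tau')$.
\end{lemma}

\begin{proof}
Let $\fri^{\rs}\subset\fri$ and $Q_n^{\rs}\subset Q_n$ be the loci where the reduction modulo $t$ is regular semisimple, and let $\frt^{\rs}_n$ be the variety $\frt^{\rs}(\calO/t^n)$. A regular semisimple element of $\frb$ is $B$-conjugate into $\frt$. As \eqref{torsor} is smooth, Hensel's lemma shows that every element of $\fri^{\rs}$ is $\bI$-conjugate into $\frt^{\rs}(\calO)$. Thus $\frt_n^{\rs}\to Q_n^{\rs}$ is surjective. It is smooth because $[\fri,\xi]+\frt(\calO)=\fri$ for $\xi\in\frt^{\rs}(\calO)$.

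Suppose that $\xi\in\frt^{\rs}(\calO)$ and $\Ad(g^{-1})\xi\in\fri$. The latter element has unit discriminant, so it lies in $\fri^{\rs}$. After changing $g$ within $g\bI$ it lies in $\frt^{\rs}(\calO)$, and then $g$ normalizes $T$. Therefore
\begin{equation}\label{rs}
(\frt_n^{\rs}\times_{Q_n}Z_{d,n})_{\textup{red}}=\frt_n^{\rs}\times(\tilW\cap Y_d).
\end{equation}

For $w\in\tilW\cap Y_d$, let $Z_w\subset Z_{d,n}$ be the part where $g\in\bI w\bI$. Before division by $\bI_n$, it is a vector bundle over the Schubert cell $\bI w\bI/\bI$. The cell has dimension $\ell(w)$. The fiber of the bundle is the image of $\fri\cap\Ad(w)\fri$ in $\fri_n$, which has codimension $\ell(w)$. So every $Z_w$ is irreducible of the same dimension as $Q_n$. By Lemma \ref{l:cycles}(1), the classes $[\overline{Z}_w]$ form a basis of $\Tr(Z_{d,n}/Q_n)$.

By \eqref{rs} and smooth descent, $\overline{Z}_w\to Q_n$ is an isomorphism over $Q_n^{\rs}$, and the stalk of $[\overline{Z}_w]$ at every $\xi\in\frt^{\rs}(k)$ is $w$. This proves that $\wt$ is independent of $\xi$ and bijective. Finally, $q(\xi,w)=\Ad(w^{-1})\xi$ lies again in $\frt^{\rs}(k)$. Taking the stalk at $\xi$ in the definition of $\tau*\tau'$ therefore gives $\wt(\tau)\wt(\tau')$.
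\end{proof}

\subsection{The action of universal transfers}
The formula $g\bI\mapsto\Ad(g^{-1})\gamma$ defines a morphism $M\to Q_n$, and
\begin{equation*}
Z_M:=M\times_{Q_n}Z_{d,n}=\{(g_1\bI,g_2\bI)\in M\times M\mid g_1^{-1}g_2\bI\in Y_d\}.
\end{equation*}
The condition is symmetric in $g_1$ and $g_2$, so both projections $p,q:Z_M\to M$ are proper. They lie over the maps $p,q$ of \S\ref{ss:univ}. Pulling $\tau\in\calT$ back to $M$, we obtain an operator (see \S\ref{ss:op})
\begin{equation*}
\tau_\#:\upH^i_{(c)}(M)\xrightarrow{q^*}\upH^i_{(c)}(Z_M)\xrightarrow{\tau}\upH^i_{(c)}(M).
\end{equation*}

\begin{prop}\label{p:springer}
For every $\tau\in\calT$, the operator $\tau_\#$ is the Springer action of $\wt(\tau)$.
\end{prop}

\begin{proof}
Formula \eqref{comp} gives $(\tau*\tau')_\#=\tau_\#\tau'_\#$. By Lemma \ref{l:weight}, it is enough to find, for each $w$ in $\Omega$ or in some $W_\bP$, a universal transfer of weight $w$ which acts as $w$.

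For $\omega\in\Omega$, take the transfer given by the section $\xi\mapsto(\xi,\omega\bI)$ of $p$.

Let $w\in W_\bP$. By \eqref{endo}, the Springer endomorphism $w$ of $\pi_*\Ql$ is a transfer for the first projection of $[\frb_L/B_L]\times_{[\frl/L]}[\frb_L/B_L]$. For large $d$ and $n$, the base change of this projection along $Q_n\to[\frb_L/B_L]$ is the closed substack of $Z_{d,n}$ where $g\in\bP$. This gives a universal transfer. Its weight is $w$, by the description of the stalks of $\pi_*\Ql$ in \S\ref{ss:actions}. By \eqref{cart}, its pullback to $M$ corresponds under \eqref{endo} to the endomorphism $w$ of $\nu_*\Ql$. Hence it acts as $w$.
\end{proof}

\section{Proof of the local main theorem}\label{s:proof}

\subsection{Families with constant invariants}\label{ss:fam}
Let $C_\gamma\subset\frg_F$ be the adjoint orbit of $\gamma$. It is a closed subscheme, isomorphic to $G_F/G_\gamma$, and it is the fiber through $\gamma$ of the adjoint quotient map. Let $S$ be an algebraic stack locally of finite type over $k$; schemes suffice for Theorem \ref{th:loc}. A {\em $\gamma$-family} over $S$ consists of
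\begin{itemize}
\item a $G$-torsor $\calE$ on $S\times_k\Spec\calO$, with a $B$-reduction $\calE^B$ along $t=0$;
\item a section $\varphi$ of $\Ad(\calE)$ which lies in $\Ad(\calE^B)$ along $t=0$ and takes values in $C_\gamma$ over $S\times_k\Spec F$.
\end{itemize}
Reduction modulo $t^n$ gives a morphism $S\to Q_n$. We put $Z_S=S\times_{Q_n}Z_{d,n}$, which does not depend on $n$.

Since $G_\gamma$ is commutative, each $h\in G_\gamma(F)$ defines a $G$-equivariant morphism
\begin{equation}\label{hat}
\widehat{h}:C_\gamma\to G_F,\qquad\Ad(g)\gamma\mapsto ghg^{-1},
\end{equation}
and $\widehat{h}(\xi)$ centralizes $\xi$. Since $C_\gamma$ is closed, the matrix entries of $\widehat{h}(\xi)^{\pm1}$ are polynomials in $\xi$ with coefficients in $F$. For integral $\xi$, their poles are therefore bounded in terms of $\gamma$ and $h$ alone. If $d$ exceeds this bound, the formula
\begin{equation*}
\xi\mapsto(\xi,\widehat{h}(\xi)\bI),
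\end{equation*}
where $\xi$ is the expression of $\varphi$ in a local trivialization, defines a section $s_h$ of $Z_S\to S$.

\begin{prop}\label{p:key}
For each $W$-orbit $\Lambda\subset\xcoch(T)$ there is a universal transfer $\theta_\Lambda$ with the following property. Let $\gamma$ be regular semisimple, let $h_\lambda$ be as in \S\ref{ss:sigma}, and let $d$ be large in terms of these data. Then for every $\gamma$-family over a stack $S$ of finite type,
\begin{equation*}
\theta_\Lambda|_S=\sum_{\lambda\in\Lambda}[s_{h_\lambda}]\quad\text{in }\Tr(Z_S/S).
\end{equation*}
\end{prop}

We construct $\theta_\Lambda$ in \S\ref{ss:two}--\ref{ss:theta} and prove the formula in \S\ref{ss:keyproof}.

\subsection{Adding a moving point}\label{ss:two}
Let $\Aone=\Spec k[x]$ and $f=t(t-x)$. For a $k[x]$-algebra $R$, put
\begin{equation*}
\calO_R=\varprojlim_nR[t]/(f^n),\qquad F_R=\calO_R[1/f].
\end{equation*}
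Let $\calI(R)\subset G(\calO_R)$ and $\frI(R)\subset\frg(\calO_R)$ consist of the elements whose value at $t=0$ lies in $B$ and in $\frb$, respectively. The sheaf quotient $R\mapsto G(F_R)/\calI(R)$ is a $G/B$-bundle over the Beilinson--Drinfeld Grassmannian of the two points $0$ and $x$. It is ind-projective over $\Aone$; see \cite[\S3]{Ga} and \cite[\S3.1]{Zhu}. More precisely, it is the union of the projective $\Aone$-schemes $\calY_d$ on which $f^dg$ and $f^dg^{-1}$ have entries in $\calO_R$.

Repeat the definitions of \S\ref{ss:univ} with $f,\calI,\frI,\calY_d$ in place of $t,\bI,\fri,Y_d$. For $n>2d$ we get a proper representable morphism
\begin{equation*}
\calZ_{d,n}\to\calQ_n=[\frI_n/\calI_n]
\end{equation*}
over $\Aone$, whose fiber at $x=0$ is $Z_{2d,2n}\to Q_{2n}$. The stack $\calQ_n$ is smooth and irreducible, because $\frI_n$ is a vector bundle and $\calI_n$ is a smooth group scheme over $\Aone$.

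\subsection{Construction of $\theta_\Lambda$}\label{ss:theta}
If $x$ is invertible in $R$, then $\calO_R=R[[t]]\times R[[t-x]]$, and loops are pairs. Let $\calQ_n^\circ\subset\calQ_n$ be the open substack where $x\neq0$ and the value $\xi|_{t=x}$ is regular semisimple. Passing to jets in the torsor \eqref{torsor}, we find
\begin{equation*}
\calQ_n^\circ=Q_n\times[\frt_n^{\rs}/N_G(T)_n]\times(\Aone-\{0\}),
\end{equation*}
where the subscript $n$ in the middle factor means jets modulo $(t-x)^n$. Replacing $\frt_n^{\rs}$ by $\frt_n^{\rs}\times\Lambda$ defines a finite \'etale cover $E\to\calQ_n^\circ$. For large $d$, sending $\lambda\in\Lambda$ to the coset of the loop $(1,\lambda(t-x))$ is equivariant under $\bI_n\times N_G(T)_n$. It thus defines a $\calQ_n$-morphism $E\to\calZ_{d,n}$.

In intrinsic terms, a point of $E$ above $\xi\in\frI(R)$ is a cocharacter $\mu$ of the centralizer of $\xi$ over $R[[t-x]]$ which lies in the conjugacy class given by $\Lambda$. It is sent to the loop $(1,\mu(t-x))$.

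Push the trace map of $E\to\calQ_n^\circ$ forward to $\calZ_{d,n}$. By Lemma \ref{l:cycles}(2), the result extends to a transfer $\Theta\in\Tr(\calZ_{d,n}/\calQ_n)$. We define $\theta_\Lambda\in\calT$ to be the restriction of $\Theta$ to $x=0$. The element $\gamma$ plays no role in this construction.

\subsection{Proof of Proposition \ref{p:key}}\label{ss:keyproof}
Put $R_0=k[[y]]$ and $x=y^m$, with $m$ as in \S\ref{ss:sigma}. By Weierstrass division, $\calO_{R_0}=k[[y,t]]$, and this ring contains $\calO$. So for each $R_0$-algebra $R$ we have natural maps $\calO\to\calO_R$ and $F\to F_R$.

Write $S_R=S\times_k\Spec R$. Given $\Spec R'\to S_R$, pull the $\gamma$-family back along
\begin{equation*}
\Spec\calO_{R'}\to\Spec R'\times_k\Spec\calO\to S\times_k\Spec\calO.
\end{equation*}
\'Etale locally on $\Spec R'$, the pair $(\calE,\calE^B)$ becomes trivial, and $\varphi$ becomes an element of $\frI(R')\cap C_\gamma(F_{R'})$. This defines a morphism $S_R\to\calQ_n$, compatibly with change of $R$.

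The construction \eqref{hat} applies to any $h\in G_\gamma(F_R)$, the polynomials now having coefficients in $F_R$. It gives a section $s_h$ of $\calZ_{d,n}$ over $S_R$, as soon as $d$ exceeds a bound which is independent of the family. We shall use finitely many elements $h$, none of which depends on the family, and we take $d$ and $n$ large enough for all of them.

In the ring $F'\otimes_FF_{R_0}=F_{R_0}[u]/(u^m-t)$, the element $u-y$ divides $u^m-y^m=t-x$, so it is a unit. Hence $\rho_\lambda(u-y)\in G_\gamma(F_{R_0})$ is defined, and its value at $y=0$ is $h_\lambda$. The proposition says that the two transfers
\begin{equation}\label{two}
\Theta|_{S_{R_0}}\qquad\text{and}\qquad\sum_{\lambda\in\Lambda}[s_{\rho_\lambda(u-y)}]
\end{equation}
agree at $y=0$. By Lemma \ref{l:rigid}(2), it suffices to show that they agree over $S_\kappa$, where $\kappa$ is an algebraic closure of $k((y))$.

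\medskip
{\em The first transfer.} Let $u_1\in\kappa[[t-x]]$ be the $m$-th root of $t$ with constant term $y$. Since $t$ is a unit in $\kappa[[t-x]]$, the map $\calO\to\kappa[[t-x]]$ extends to $F$, and then to $F'$ by $u\mapsto u_1$. So on the disk around $x$, the section $\varphi$ takes values in $C_\gamma$. In particular $S_\kappa$ maps to $\calQ_n^\circ$. On this disk \eqref{hat} identifies the centralizer of $\varphi$ with $G_\gamma$, whose cocharacters in the class $\Lambda$ are the $\lambda_\gamma$ with $\lambda\in\Lambda$. Thus $E$ pulls back to the trivial cover $S_\kappa\times\Lambda$, and
\begin{equation}\label{first}
\Theta|_{S_\kappa}=\sum_{\lambda\in\Lambda}[s_{(1,\lambda_\gamma(t-x))}].
\end{equation}

\medskip
{\em The second transfer.} We have
\begin{equation*}
F'\otimes_FF_\kappa=\kappa((u))\times\prod_{\zeta^m=1}\kappa((t-x)),
\end{equation*}
where $u\mapsto\zeta u_1$ in the factor indexed by $\zeta$. Let $\delta$ be the element which is $t-x$ in the factor $\zeta=1$ and is $1$ in all the other factors. By the definition of the norm,
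\begin{equation}\label{delta}
\rho_\lambda(\delta)=(1,\lambda_\gamma(t-x)).
\end{equation}
Now $u-y$ is a uniformizer in the factor $\zeta=1$, and in each of the other factors it is a power series with nonzero constant term. Hence $u-y=\epsilon\delta$, where all $m+1$ components of $\epsilon$ are power series with nonzero constant term.

Let $P=\Spec R\subset\Spec\kappa[c]$ be the open set where none of the constant terms of $\epsilon_c=1-c+c\epsilon$ vanishes. It is connected and contains $c=0$ and $c=1$. The element
\begin{equation}\label{homotopy}
\rho_\lambda(\epsilon_c\delta)\in G_\gamma(F_R)
\end{equation}
gives a family of sections over $S_\kappa$, parametrized by $P$. Lemma \ref{l:rigid}(1) shows that $[s_{\rho_\lambda(u-y)}]=[s_{\rho_\lambda(\delta)}]$ over $S_\kappa$. By \eqref{first} and \eqref{delta}, the two transfers \eqref{two} agree over $S_\kappa$. \qed

\subsection{Conclusion of the proof of Theorem \ref{th:loc}}\label{ss:conclusion}
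First apply Proposition \ref{p:key} to a constant element of $\frt^{\rs}(k)$ in the role of $\gamma$, and to the trivial family over $S=\Spec k$. We may take $m=1$ and $g_0=1$, so that $h_\lambda=t^\lambda$. The proposition then reads
\begin{equation}\label{wttheta}
\wt(\theta_\Lambda)=z_\Lambda.
\end{equation}

Now let $\gamma$ be arbitrary and $M=\Spr_\gamma$. By \eqref{wttheta} and Proposition \ref{p:springer}, $z_\Lambda$ acts on $\upH^i_{(c)}(M)$ as $(\theta_\Lambda)_\#$.

Beauville--Laszlo gluing \cite{BL} gives a tautological $G$-torsor on $\Fl\times\Spec k[t]$, with a $B$-reduction along $t=0$ and a trivialization elsewhere. Pull it back to $M\times\Spec\calO$. By the definition of $M$, the section $\gamma$ of its adjoint bundle extends across $t=0$ and yields a $\gamma$-family. For $h\in G_\gamma(F)$ we have
\begin{equation*}
q(s_h(g\bI))=g\cdot g^{-1}hg\,\bI=hg\bI,
\end{equation*}
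so $[s_h]_\#=h^*$. By Proposition \ref{p:key}, there is a single $d$ for which $\theta_\Lambda$ and $\sum[s_{h_\lambda}]$ agree on every open subset of $M$ of finite type. They therefore define the same operator (\S\ref{ss:op}). So $z_\Lambda$ acts as $\sum_{\lambda\in\Lambda}h_\lambda^*$, which is the action of $\sigma_\gamma(z_\Lambda)$ by \eqref{sigma}. \qed

\section{From local to global}\label{s:glob}

\subsection{The global actions}\label{ss:globaldef}
We recall from \cite[\S3]{Y} how the objects in Theorem \ref{th:glob} look at a point $(a,v)\in(\Ah\times X)(k)$. Let $D$ be the divisor on $X$ used to define the Hitchin fibration. The fiber $M=\Mpar_{a,v}$ classifies triples $(\calE,\varphi,\calE^B)$. Here $\calE$ is a $G$-torsor on $X$, $\varphi$ is a section of $\Ad(\calE)(D)$ with invariants $a$, and $\calE^B$ is a $B$-reduction at $v$ compatible with $\varphi$. The stalk of $\mathbf{R}^i\fpar_!\Ql$ is $\upH^i_c(M)$. We choose a uniformizer $t$ at $v$ and trivialize $\calO_X(D)$ there.

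The group $\tilW$ acts on the stalk by the recipe of \S\ref{ss:actions}. The square \eqref{cart} is formed with the parahoric Hitchin fiber as $M_\bP$, and $\omega\in\Omega$ acts through the Hecke modification at $v$ of relative position $\omega$.

Let $J_a$ be the regular centralizer group scheme on $X$ \cite{Ngo}. It acts on each triple $(\calE,\varphi,\calE^B)$ by automorphisms, which are given by \eqref{hat} where $a$ is regular semisimple. The stack $\calP_a$ of $J_a$-torsors then acts on $M$ by twisting.

Finally, let $v'$ be a geometric point of $X$ where $a$ is regular semisimple. On the formal disk at $v'$, the group $J_a$ is identified with $T$, canonically up to $W$. Fix one such identification, and let $\calL_\lambda$ be obtained from the trivial $J_a$-torsor by regluing at $v'$ with the value of $\lambda$ on a uniformizer. The stalk of $\sigma(z_\Lambda)$ at $a$ is
\begin{equation}\label{sigmaglob}
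\sum_{\lambda\in\Lambda}[\calL_\lambda]\in\Ql[\pi_0(\calP_a)].
\end{equation}
This sum is locally constant in $v'$, so it does not depend on $v'$.

\subsection{Proof of Theorem \ref{th:glob}}
Equality of two maps of (ind-)constructible sheaves can be tested on geometric stalks. After extending $k$, we may thus work at a $k$-point $(a,v)$.

Let $\gamma\in\frg(F)$ have the same invariants as $a$ on the punctured disk at $v$; for instance, use the Kostant section. Then $J_a|_{\Spec F}=G_\gamma$, and the universal triple restricts to a $\gamma$-family on $M\times\Spec\calO$. By Beauville--Laszlo gluing, $Z_M$ classifies two points of $M$ together with an isomorphism of their pairs $(\calE,\varphi)$ away from $v$, of relative position in $Y_d$. This description is symmetric, so both projections $p,q:Z_M\to M$ are proper and representable. They lie over the maps $p,q$ of \S\ref{ss:univ}, and the part of $Z_M$ where $g\in\bP$ is $M\times_{M_\bP}M$. The proof of Proposition \ref{p:springer} therefore applies to $M$ without change.

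For $h\in G_\gamma(F)$, let $\calL(h)\in\calP_a(k)$ be the trivial torsor reglued at $v$ by $h$. The map $q\circ s_h$ reglues a triple at $v$ by $\widehat{h}(\varphi)$, that is, it twists the triple by $\calL(h)$. As in \S\ref{ss:conclusion}, we conclude from \eqref{wttheta} and Propositions \ref{p:springer} and \ref{p:key} that $z_\Lambda$ acts on $\upH^i_c(M)$ as $\sum_{\lambda\in\Lambda}[\calL(h_\lambda)]$.

It remains to identify this sum with \eqref{sigmaglob}. The substitution $t\mapsto y^m$ defines a point $v':\Spec R_0\to\Spec\calO\to X$. For an $R_0$-algebra $R$, the completion of $X_R$ along the divisor $v+v'$ has coordinate ring $\calO_R$. Regluing along this divisor attaches a point $\calL(h)\in\calP_a(R)$ to every $h\in G_\gamma(F_R)$. The family $\calL(\rho_\lambda(u-y))$ over $\Spec R_0$ has special point $\calL(h_\lambda)$. The family \eqref{homotopy} joins its geometric generic point to $\calL(\rho_\lambda(\delta))$. By \eqref{delta}, this last torsor is $\calL_\lambda$ for the $\kappa$-point $v'$. Hence $\calL(h_\lambda)$ and $\calL_\lambda$ lie in the same component of $\calP_a$. \qed

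\appendix

\section{Transfers}\label{a:tr}

Transfers are cohomological correspondences between constant sheaves, and the facts below are standard. Throughout, $p:Z\to S$ is a proper representable morphism of algebraic stacks.

\subsection{Operations}
A transfer for $Z/S$ can be {\em pulled back} along any $S'\to S$, by proper base change. A transfer for $p':Z'\to S$ can be {\em pushed forward} along an $S$-morphism $Z'\to Z$, by composing it with the restriction map $p_*\Ql\to p'_*\Ql$. Transfers $\tau$ for $Z/S$ and $\tau'$ for $Z'/Z$ have a {\em composite} $\tau\circ p_*\tau'\in\Tr(Z'/S)$, which we write as $\tau\circ\tau'$. Pushforward and composition commute with pullback.

\subsection{Operators}\label{ss:op}
Let $M$ be locally of finite type over $k$, and let $p,q:Z\to M$ be proper and representable. A transfer $\tau$ for $p$ induces maps $\upH^i_{(c)}(p^{-1}U)\to\upH^i_{(c)}(U)$ for the open subsets $U\subset M$ of finite type. Passing to the limit or colimit and composing with $q^*$, we get an endomorphism $\tau_\#$ of $\upH^i_{(c)}(M)$. By construction it depends only on the restrictions $\tau|_U$. It is unchanged by pushforward along a morphism commuting with both $p$ and $q$. For a section $s$ of $p$ we have $[s]_\#=(q\circ s)^*$.

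Let $(Z',p',q',\tau')$ be a second such datum, and let $\textup{pr}:Z\times_{q,p'}Z'\to Z'$ be the projection. Naturality of base change gives $q^*\circ\tau'=(q^*\tau')\circ\textup{pr}^*$ on cohomology. Hence
\begin{equation}\label{comp}
\tau_\#\tau'_\#=(\tau\circ q^*\tau')_\#.
\end{equation}

Suppose that $\nu:M\to M'$ is proper and representable, and take $Z=M\times_{M'}M$. Adjunction and proper base change give
\begin{equation}\label{endo}
\End(\nu_*\Ql)=\Hom(\nu^*\nu_*\Ql,\Ql)=\Tr(Z/M),
\end{equation}
compatibly with base change in $M'$. The endomorphism corresponding to $\tau$ is $\nu_*\tau$ composed with the unit $\nu_*\Ql\to\nu_*\nu^*\nu_*\Ql=\nu_*p_*\Ql$, and this unit is $q^*$. So that endomorphism induces $\tau_\#$ on cohomology.

\begin{lemma}\label{l:cycles}
Let $S$ be smooth, irreducible and of finite type over $k$, of dimension $e$.
\begin{enumerate}
\item If $\dim Z\leq e$, then $\Tr(Z/S)$ has a basis formed by classes $[C]$, where $C$ runs over the $e$-dimensional irreducible components of $Z$. These classes are compatible with restriction to open substacks of $S$. If $C$ is the image of a section $s$, then $[C]=[s]$.
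\item Let $E$ be a finite \'etale cover of an open substack $S^\circ\subset S$, and let $E\to Z$ be an $S$-morphism. The pushforward to $Z|_{S^\circ}$ of the trace map of $E/S^\circ$ extends to an element of $\Tr(Z/S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $p$ is proper and $S$ is smooth,
\begin{equation*}
\Tr(Z/S)=\upH^0(Z,p^!\Ql)=\upH^{-2e}(Z,\mathbb{D}_Z)=\upH^{\textup{BM}}_{2e}(Z),
\end{equation*}
where $\mathbb{D}_Z$ is the dualizing complex. This is Borel--Moore homology in the top degree, and we take for $[C]$ the fundamental classes.

(2) Replace $Z$ by the closure of the image of $E$, which has dimension at most $e$. By (1), the restriction map $\Tr(Z/S)\to\Tr(Z|_{S^\circ}/S^\circ)$ is then surjective.
\end{proof}

\begin{lemma}\label{l:rigid}
Let $S$ be of finite type over an algebraically closed field $k$.
\begin{enumerate}
\item Let $P$ be a connected $k$-variety and $s:S\times P\to Z$ an $S$-morphism. Then $[s_c]\in\Tr(Z/S)$ does not depend on $c\in P(k)$.
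\item Let $\tau$ be a transfer for a proper representable morphism to $S_{k[[y]]}$. If $\tau$ vanishes on the geometric generic fiber $S_\kappa$, then it vanishes on the special fiber $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the K\"unneth formula, $[s_c]$ is the composite
\begin{equation*}
p_*\Ql\xrightarrow{s^*}\Ql\otimes\mathbf{R}\Gamma(P,\Ql)\xrightarrow{1\otimes c^*}\Ql.
\end{equation*}
The map $c^*:\mathbf{R}\Gamma(P,\Ql)\to\Ql$ lies in the derived category of vector spaces, so it is determined by its effect on $\upH^0(P)=\Ql$. This effect does not depend on $c$.

(2) For a complex $\calF$ on $S_{k[[y]]}$, the nearby cycles $\Psi\calF$ depend functorially on $\calF|_{S_\kappa}$, and there is a natural map $\calF|_S\to\Psi\calF$. Applying this to $\tau:\calF=p_*\Ql\to\Ql$ gives a commutative square
\begin{equation*}
\xymatrix{\calF|_S\ar[r]\ar[d]_{\tau|_S} & \Psi\calF\ar[d]^{\Psi\tau=0}\\ \Ql\ar[r] & \Psi\Ql.}
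\end{equation*}
The bottom arrow is an isomorphism. Indeed, this can be checked on a smooth chart of $S$, and every scheme of finite type over a field is universally locally acyclic over that field \cite[Corollaire 2.16]{De}. Hence $\tau|_S=0$.
\end{proof}

\end{document}
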